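\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cob}{\mathbf{4Cob}}
\newcommand{\Cobd}{\mathbf{4Cob}^{\mathrm{dec}}}
\newcommand{\sVect}{\mathbf{sVect}}
\newcommand{\HMfrom}{\widehat{\mathit{HM}}}
\newcommand{\HMto}{\check{\mathit{HM}}}
\newcommand{\HMbar}{\overline{\mathit{HM}}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

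\title{Seiberg--Witten theory and Atiyah's axioms:\\
Four-dimensional TQFTs and Frobenius superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the Seiberg--Witten invariants are the partition function of a
Topological Quantum Field Theory (TQFT) in the strict sense: a symmetric monoidal
functor defined on all oriented $4$-dimensional cobordisms, with finite-dimensional
$\Z/2$-graded state spaces. We show that an invariant which vanishes for $b_1>0$
comes from such a functor if and only if its gluing matrices along connected
$3$-manifolds have finite rank. We then prove a finite-dimensional gluing formula for
the Seiberg--Witten series that needs neither positive classes on the two sides nor a
twist on the $3$-manifold. It follows that a single TQFT computes the square of the
full Seiberg--Witten series of all closed $4$-manifolds with $H_1(X;\F_p)=0$ and
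$b^+\geq2$ if and only if the dimensions in which these series can be non-zero are
uniformly bounded. By the recent proof of the simple type conjecture, this TQFT
exists. On simply connected manifolds with $b^+\geq 2$, it determines all
Seiberg--Witten invariants up to the overall sign that depends on a homology
orientation.
\end{abstract}

%
\section{Introduction}
%

A $d$-dimensional Topological Quantum Field Theory (TQFT) is a symmetric monoidal
functor from the category of oriented $d$-dimensional cobordisms to a category of
finite-dimensional vector spaces, which may be $\Z/2$-graded. Among the examples that
motivated this definition~\cite{Atiyah} was Witten's field theory for the smooth
invariants of $4$-manifolds~\cite{Witten88}, whose correlation functions he later
expressed through the Seiberg--Witten series~\cite{Witten94},
\begin{equation}
\label{eq_series}
  \SW(X,h)=\sum_{\s}\SW(X,\s)\,e^{\langle c_1(\s),h\rangle},\qquad h\in H_2(X;\R).
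\end{equation}
Here $X$ is closed with $b^+(X)\geq2$, and the sum is over the spin$^c$ structures
whose moduli spaces have dimension zero.

In dimension two, TQFTs are completely understood. A normal form for surfaces
identifies them with commutative Frobenius algebras~\cite{Abrams,Kock}, and Lauda and
Pfeiffer~\cite{LP} have extended this to surfaces with corners. They close their
article by asking for an analogous treatment of dimensions three and four. In
dimension four, however, it has not been clear whether the motivating example
satisfies the axioms at all.

Monopole Floer homology~\cite{KM} comes close, but it differs from a TQFT in three
respects. It is a functor on \emph{connected} $3$-manifolds. Its groups are usually
infinite-dimensional. And the number~\eqref{eq_series} is a secondary invariant, which
is recovered from a decomposition $X=X_1\cup_YX_2$ only under extra hypotheses. The
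pairing formulas in finite-dimensional groups require that both $X_j$ have
$b^+\geq1$, or that $h$ cuts out a non-zero class in $H_1(Y;\R)$.

There are also results that point against the existence of such a TQFT. Freedman,
Kitaev, Nayak, Slingerland, Walker and Wang~\cite{FKNSWW} have shown that unitary
TQFTs do not distinguish homeomorphic simply connected $4$-manifolds.
Reutter~\cite{Reutter} has proved the same for all semisimple TQFTs. A TQFT that
contains~\eqref{eq_series} therefore has to be non-semisimple.

Our first main result is a criterion for an invariant $f$ of closed connected
$4$-manifolds to come from a TQFT (Theorem~\ref{thm_realize}). For each connected
$3$-manifold $Y$, consider the infinite matrix with entries $f(X_1\cup_YX_2)$. If $f$
is a partition function, then these matrices have finite rank. We show that the
converse holds whenever $f$ vanishes on manifolds with $b_1>0$. No presentation of the
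$4$-dimensional cobordism category is needed. The matrices define a structure which
can be composed along trees, and we complete it to a functor by means of a
$2$-dimensional TQFT that vanishes on all surfaces of positive genus.

Our second main result is a gluing formula (Theorem~\ref{thm_gluing}). It
expresses~\eqref{eq_series} as a pairing in a finite-dimensional space that depends
only on the cut, as soon as some non-zero class of $H_1(Y;\R)$ bounds on both sides.
This includes the decompositions in which neither side has $b^+>0$ and the
coefficients on $Y$ are untwisted. In that situation, the known formula holds only
after twisting in a direction that depends on \emph{both} sides. We show that the
limit in which the twist is removed is nevertheless bilinear in data attached to each
side separately.

Together, these results lead to the following statement (Theorem~\ref{thm_main} and
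Corollary~\ref{cor_main}). Let cobordisms carry real $2$-chains, so that closed
manifolds carry a class $h$, and fix a prime $p$. \emph{There is a TQFT $Z$ such that}
\begin{equation}
\label{eq_main}
  Z(X,h)=\SW(X,h)^2
\end{equation}
\emph{for every closed connected $X$ with $H_1(X;\F_p)=0$ and $b^+(X)\geq2$ and for
every $h\in H_2(X;\R)$.} The square removes the dependence on a homology orientation.
What we prove is that this statement is \emph{equivalent} to a weak form of the simple
type conjecture. The conjecture is the subject of the recent preprint~\cite{ST}, which
we use only in order to pass from the equivalence to the statement itself. Our TQFT
vanishes on all other closed connected manifolds. In particular, we do not obtain the
invariants of manifolds with $b_1>0$.

State spaces defined from gluing matrices go back to the universal construction of
Blanchet, Habegger, Masbaum and Vogel~\cite{BHMV}, and structures that compose along
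trees are algebras over cyclic operads~\cite{GK}. Rank conditions characterize certain
partition functions of graphs~\cite{FLS}, and the corresponding realization problem
for surfaces, including the $\Z/2$-graded case, has been studied by Khovanov, Ostrik
and Kononov~\cite{KOK}. For $Y=T^3$, linear gluing formulas are due to Morgan, Mrowka
and Szab\'o~\cite{MMS} and to Taubes~\cite{Taubes}. Product formulas with twisted
coefficients along general $Y$ can be found in~\cite{KM} and, for Heegaard Floer
homology, in the work of Jabuka and Mark~\cite{JM}. All the analysis on which our
gluing formula rests is that of Kronheimer and Mrowka~\cite{KM}.

Section~\ref{sect_algebra} contains the algebra: a Frobenius algebra without handles,
and a result on linking numbers in chain complexes. In Section~\ref{sect_cob}, we
define the category of decorated cobordisms and prove the realization criterion. In
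Section~\ref{sect_sw}, we prove the gluing formula and the main theorem. In
Section~\ref{sect_other}, we remove the decorations and show that they cannot be
replaced by spin$^c$ structures. Section~\ref{sect_conclusion} describes what remains
open.

%
\section{Frobenius algebras and Koszul complexes}
%
\label{sect_algebra}

\subsection{A Frobenius algebra without handles}

Let $\sVect$ be the symmetric monoidal category of finite-dimensional $\Z/2$-graded
real vector spaces and even linear maps, with the Koszul sign rule. A commutative
Frobenius algebra $(\Lambda,\mu,1,\Delta,\epsilon)$ in any symmetric monoidal category
determines a symmetric monoidal functor $S\mapsto\Lambda(S)$ on oriented
$2$-dimensional cobordisms. A connected surface of genus $g$ is sent to a composite of
multiplications, $g$ copies of the handle operator $\mu\circ\Delta$, and
comultiplications, with a unit or counit if the source or target is
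empty~\cite{Abrams,Kock,LP}.

\begin{defn}
Let $\Lambda$ be the exterior algebra on two odd generators $\theta_1,\theta_2$, with
the counit
\begin{equation}
  \epsilon(1)=\epsilon(\theta_1\theta_2)=1,\qquad
  \epsilon(\theta_1)=\epsilon(\theta_2)=0.
\end{equation}
\end{defn}

\begin{prop}
\label{prop_frob}
The algebra $\Lambda$ is a commutative Frobenius algebra in $\sVect$. We have
$\Lambda(S^2)=1$, and $\Lambda(S)=0$ if some component of $S$ has positive genus.
\end{prop}

\begin{proof}
The form $\epsilon(ab)$ is even. Its matrices in the bases $(1,\theta_1\theta_2)$ and
$(\theta_1,\theta_2)$ are
$\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and so it is
non-degenerate. The value of the sphere is $\epsilon(1)=1$. The handle operator is
multiplication by the element $c$ for which $\epsilon(ca)$ is the supertrace of
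multiplication by $a$. This supertrace vanishes for $a=1$ and for all nilpotent $a$.
Hence $c=0$.
\end{proof}

\subsection{Linking numbers in chain complexes}

Let $V$ be a finite-dimensional real vector space. For a linear subspace
$L\subseteq V$, we write $P_L$ for the ring of polynomial functions on $L$ and $A_L$
for its completion at the origin. Put $P=P_V$ and $A=A_V$, and let $\m$ be the maximal
ideal of $A$. If $\ell\subseteq V$ is a line with linear coordinate $\eps$, then
$A_\ell=\R[[\eps]]$. The constant term $\CT\colon\R((\eps))\to\R$ of a Laurent series
does not depend on the choice of $\eps$.

\begin{defn}
A $\Z$-graded chain complex $Q$ of finitely generated free $A$-modules is called
\emph{punctual} if each $H_n(Q)$ is finite-dimensional over $\R$. It need not be
bounded.
\end{defn}

At a prime other than $\m$, a punctual complex becomes an exact complex of free modules
over a regular local ring. Its modules of cycles are then syzygies of arbitrarily high
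order, hence free, and so the localized complex is split exact. In particular,
$Q\otimes_A\R((\eps))$ is exact for every line $\ell$.

\begin{defn}
Let $Q$ be punctual and $n\in\Z$. A \emph{cycle along $L_1$} is an element
$x\in Q_n\otimes_AA_{L_1}$ with $\del x=0$. A \emph{cocycle along $L_2$} is an
$A$-linear map $\varphi\colon Q_{n+1}\to A_{L_2}$ with $\varphi\del=0$. For a line
$\ell\subseteq L_1\cap L_2$, their \emph{linking number} is
\begin{equation}
  \lk_\ell(\varphi,x):=\varphi|_\ell(y)\in\R((\eps)),
\end{equation}
where $y\in Q_{n+1}\otimes_A\R((\eps))$ is any solution of $\del y=x|_\ell$.
\end{defn}

By exactness, a solution exists and the result does not depend on it. Computing $y$
involves dividing by functions of the direction of $\ell$. The next proposition says
that this dependence disappears from the constant term.

\begin{prop}
\label{prop_link}
Let $Q$ be punctual and $n\in\Z$. There are a finite-dimensional real vector space $E$,
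a vector $e(L_1,x)\in E$ for each subspace $L_1$ and cycle $x$ along it, and a covector
$e^*(L_2,\varphi)\in E^*$ for each subspace $L_2$ and cocycle $\varphi$ along it, such
that
\begin{equation}
  \CT\bigl(\lk_\ell(\varphi,x)\bigr)=\langle e^*(L_2,\varphi),e(L_1,x)\rangle
\end{equation}
for every line $\ell\subseteq L_1\cap L_2$.
\end{prop}

\begin{proof}
We bring $Q$ into a normal form in which the differential is affine linear on $V$.

\medskip\noindent
I) \emph{We may assume that $Q$ is bounded.} The statement involves only the segment
\begin{equation}
  Q_{n+2}\longrightarrow Q_{n+1}\longrightarrow Q_n\longrightarrow Q_{n-1}.
\end{equation}
Continue it to the left by a finite free resolution of $\ker(Q_{n+2}\to Q_{n+1})$, and
to the right by the dual of a finite free resolution of $\ker(Q_{n-1}^*\to Q_n^*)$. At
a prime other than $\m$, both kernels are free direct summands, and so the new complex
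is exact there. It is therefore punctual.

\medskip\noindent
II) \emph{The complex $Q$ is quasi-isomorphic to a bounded complex $M$ of
finite-dimensional $A$-modules.} We choose submodules $S_k\subseteq Q_k$ of finite
codimension by descending induction. Given $S_{k+1}$, the submodule $\del S_{k+1}$ has
finite codimension in the module $Z_k$ of $k$-cycles. By the Artin--Rees lemma,
$\m^NQ_k\cap Z_k\subseteq\del S_{k+1}$ for some $N$. Put $S_k=\del S_{k+1}+\m^NQ_k$.
Then $S$ is an exact subcomplex, and we take $M=Q/S$.

\medskip\noindent
III) \emph{The normal form.} Choose a basis of $V$. Let $t_1,\ldots,t_b$ be the
corresponding coordinates and $\iota_1,\ldots,\iota_b$ the contractions of
$\bigwedge V^*$ with the basis vectors. Put $N=\bigwedge V^*\otimes_\R M$, and equip
$K=P\otimes_\R N$ with the differential
\begin{equation}
\label{eq_normal}
  \del=\kappa+\delta,\qquad
  \kappa=\sum_it_i\,\iota_i,\qquad
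  \delta=\del_M-\sum_i\iota_i\otimes t_i^M.
\end{equation}
Here $t_i^M$ is the action of $t_i$ on $M$, and $\del_M$ carries the Koszul sign. The
map $K\to M$ which multiplies $P$ into $M$ in exterior degree zero is a
quasi-isomorphism. Indeed, the construction is exact in $M$, the complex $M$ has a
finite filtration whose quotients are shifts of $\R=A/\m$, and for $M=\R$ we obtain the
Koszul resolution. Thus $K$ is locally split exact away from the origin, and there are
chain maps
\begin{equation}
  F\colon Q\to K\otimes_PA,\qquad G\colon K\otimes_PA\to Q,\qquad
  GF=\id+\del H+H\del.
\end{equation}
Note that $\kappa$ raises the polynomial degree by one, whereas $\delta$ preserves it.

\medskip\noindent
IV) \emph{For every subspace $L$, each homology class of $K\otimes_PA_L$ has a constant
representative, and so has each cohomology class of its dual.} The homology of
$K\otimes_PP_L$ is supported at the origin and is therefore unchanged by completion.
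So there is a polynomial representative. Suppose that its degree is $d\geq1$. Its
leading term is then annihilated by $\kappa$. But $(P_L\otimes N,\kappa)$ is a direct
sum of copies of the Koszul complex of $P_L$, which is exact in positive polynomial
degrees. The leading term is thus $\kappa\gamma$ with $\gamma$ homogeneous of degree
$d-1$, and subtracting $\del\gamma$ lowers the degree. The dual Koszul complex is also
exact in positive polynomial degrees, and so the same argument applies to cocycles.

\medskip\noindent
V) \emph{If $\sigma\in N_n$ is a constant cycle along a line $\ell$, then
$\sigma=\del\beta$ for some $\beta\in\eps^{-1}\R[\eps^{-1}]\otimes N_{n+1}$.} Write
$\ell=\{\eps v\}$. Along $\ell$, we have $\del=\eps\,\iota_v+\delta$, and contraction
with $v\neq0$ is exact on $N$. Since $K$ is locally split exact away from the origin,
there is a solution $\beta$ which is a Laurent polynomial. Suppose that its highest
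term is $\eps^d\beta_d$ with $d\geq0$. The coefficient of $\eps^{d+1}$ in
$\del\beta=\sigma$ gives $\iota_v\beta_d=0$. So $\beta_d=\iota_v\gamma$, and
$\beta-\del(\eps^{d-1}\gamma)$ is a solution of lower degree.

\medskip\noindent
VI) \emph{The pairing.} By step IV, we can choose decompositions
\begin{equation}
  Fx=\sigma+\del u\quad\text{along }L_1,\qquad
  \varphi G=\tau+w\del\quad\text{along }L_2,
\end{equation}
with constant $\sigma\in N_n$ and $\tau\in N_{n+1}^*$. The first choice involves only
$(L_1,x)$, and the second only $(L_2,\varphi)$. With $a=Gu-Hx$, we have
$x=G\sigma+\del a$. Now let $\ell\subseteq L_1\cap L_2$, and take $\beta$ from step V.
Then $y=G\beta+a$ solves $\del y=x$ along $\ell$, and so
\begin{equation}
  \lk_\ell(\varphi,x)=\tau(\beta)+w(\sigma)+\varphi(a).
\end{equation}
The first summand contains only negative powers of $\eps$, and the other two are power
series. The constant term is therefore $w(0)(\sigma)+\varphi(0)(a(0))$. We take
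\begin{equation}
  E=N_n\oplus Q_{n+1}/\m Q_{n+1},\qquad
  e(L_1,x)=(\sigma,a(0)),\qquad e^*(L_2,\varphi)=(w(0),\varphi(0)).\qedhere
\end{equation}
\end{proof}

%
\section{The category of decorated cobordisms}
%
\label{sect_cob}

All manifolds are smooth, compact and oriented. Chains are smooth singular chains with
real coefficients.

\subsection{Cobordisms}

\begin{defn}
The objects of the category $\Cobd$ are pairs $(Y,\eta)$ of a closed $3$-manifold, not
necessarily connected, and a $1$-cycle in it. A morphism $(Y,\eta)\to(Y',\eta')$ is a
cobordism $W$ from $Y$ to $Y'$ with a $2$-chain $\nu$ such that $\del\nu=\eta'-\eta$.
Morphisms are taken up to diffeomorphism relative to the boundary and up to adding
boundaries to $\nu$. Composition glues the cobordisms and adds the chains. Disjoint
union makes $\Cobd$ symmetric monoidal.

A \emph{TQFT} is a symmetric monoidal functor $Z\colon\Cobd\to\sVect$.
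\end{defn}

The endomorphisms of $\emptyset$ are the pairs $(X,h)$ of a closed $4$-manifold and a
class $h\in H_2(X;\R)$. The usual cobordism category $\Cob$ is the subcategory in which
all chains are zero. We omit the chains from the notation where possible. A connected
morphism $\emptyset\to Y$ is called a \emph{filling} of $Y$, and a connected morphism
$Y\to\emptyset$ is called a \emph{cap}.

\begin{defn}
An \emph{invariant} is a real function $f$ on the connected non-empty endomorphisms of
$\emptyset$. Its \emph{gluing matrix} at a connected object $Y$ has the entries
$f(X_2\circ X_1)$, where $X_1$ runs through the fillings and $X_2$ through the caps of
$Y$. The invariant has \emph{finite rank} if each of its gluing matrices has finite
rank.
\end{defn}

The \emph{partition function} $X\mapsto Z(X)$ of a TQFT has finite rank, because its
gluing matrix factors through $Z(Y)$. A matrix that consists of finitely many blocks of
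finite rank has finite rank, and so has the entrywise product of two matrices of finite
rank.

\subsection{Homological types}

We fix a prime $p$ for the rest of the article.

\begin{defn}
A closed connected $4$-manifold $X$ is \emph{admissible} if $H_1(X;\F_p)=0$ and
$b^+(X)\geq2$.
\end{defn}

Let $Y$ be connected, with a filling $X_1$ and a cap $X_2$, and let $X=X_2\circ X_1$.
We write
\begin{equation}
  L_j=\ker\bigl(H_1(Y;\R)\to H_1(X_j;\R)\bigr),\qquad r=\dim(L_1\cap L_2).
\end{equation}
As usual, $b^+(X_j)$ is the maximal dimension of a positive definite subspace of
$H_2(X_j;\R)$. By the Mayer--Vietoris sequence, the image $J$ of
$H_2(X_1;\R)\oplus H_2(X_2;\R)$ has codimension $r$ in $H_2(X;\R)$. Its orthogonal
complement is the image of $H_2(Y;\R)$, which lies in $J$. Hence
\begin{equation}
\label{eq_bplus}
  b^+(X)=b^+(X_1)+b^+(X_2)+r.
\end{equation}

\begin{defn}
If $H_1(Y;\F_p)\to H_1(X_j;\F_p)$ is surjective, the \emph{type} of $X_j$ consists of
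the kernel of this map, the number $b_1(X_j)$, and the number $\min(b^+(X_j),2)$. All
other fillings, and all other caps, form one further type.
\end{defn}

\begin{lem}
\label{lem_types}
For each $Y$, there are finitely many types. The types of $X_1$ and $X_2$ determine
whether $H_1(X;\F_p)=0$. If this group vanishes, they also determine $r$ and whether
$X$ is admissible.
\end{lem}

\begin{proof}
Surjectivity implies $b_1(X_j)\leq\dim H_1(Y;\F_p)$, which gives finiteness. With any
coefficients, $H_1(X)$ is the cokernel of $H_1(Y)\to H_1(X_1)\oplus H_1(X_2)$. It
vanishes if and only if both components of this map are surjective and their kernels
span $H_1(Y)$. If $H_1(X;\F_p)=0$, then $b_1(X)=0$, and so
$r=b_1(Y)-b_1(X_1)-b_1(X_2)$. The last claim follows from~\eqref{eq_bplus}.
\end{proof}

\subsection{Realization of invariants}

\begin{thm}
\label{thm_realize}
Let $f$ be an invariant that vanishes on all manifolds with $b_1>0$. Then $f$ is the
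partition function of a TQFT if and only if it has finite rank.
\end{thm}

\begin{proof}
We have seen that the condition is necessary. Assume that $f$ has finite rank.

\medskip\noindent
I) \emph{State spaces.} For connected $Y$, the gluing matrix is a pairing between the
vector spaces freely spanned by the fillings and by the caps. Let $T(Y)$ be the
quotient of the former by the kernel of the pairing. It is finite-dimensional, and the
corresponding quotient of the latter is $T(Y)^*$. For general $Y$, let $T(Y)$ be the
tensor product over the components, placed in even degree.

\medskip\noindent
II) \emph{Operators.} Let $W$ be a connected morphism whose source has the components
$Y_1,\ldots,Y_k$ and whose target has the components $Y_1',\ldots,Y_l'$. For fillings
$M_i$ of $Y_i$ and caps $N_j$ of $Y_j'$, set
\begin{equation}
\label{eq_T}
  \bigl\langle N_1\otimes\cdots\otimes N_l,\,T(W)(M_1\otimes\cdots\otimes M_k)\bigr\rangle
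  :=f\Bigl(\bigl(\coprod_jN_j\bigr)\circ W\circ\bigl(\coprod_iM_i\bigr)\Bigr).
\end{equation}
If all but one of the boundary components are closed off, then $W$ becomes a filling or
a cap of the remaining one. So~\eqref{eq_T} descends to the quotient in each variable
and defines a linear map $T(W)$. For a general morphism, we take the tensor product
over its components. Cylinders are sent to identities, and permutations of components
to permutations of tensor factors.

\medskip\noindent
III) \emph{Composition.} For $W\colon Y\to Y'$ and $W'\colon Y'\to Y''$, let $\Gamma$
be the graph with one vertex for each component of $W$ and of $W'$, and one edge for
each component of $Y'$. We claim that
\begin{equation}
\label{eq_forest}
  T(W'\circ W)=\begin{cases}
    T(W')\circ T(W)&\text{if $\Gamma$ is a forest,}\\
    0&\text{otherwise.}
  \end{cases}
\end{equation}
Suppose first that two connected cobordisms are glued along a single component $Y_0$.
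Closing off all other boundary components turns them into a filling $M$ and a cap $N$
of $Y_0$. The identity $f(N\circ M)=\langle N,M\rangle$ says that $T$ takes this gluing
to the contraction over $T(Y_0)$. In a forest, the edges can be glued one at a time,
each joining two different connected pieces. This proves the first case. If $\Gamma$
contains a cycle, then a component of $Y'$ is a non-separating hypersurface in a
component of $W'\circ W$. Every way of closing off that component yields a manifold
with $b_1>0$, and so all the matrix elements~\eqref{eq_T} vanish.

\medskip\noindent
IV) \emph{The functor.} Associate with $W\colon Y\to Y'$ the $2$-dimensional cobordism
$S(W)$ that has one boundary circle for each component of $Y$ and of $Y'$, and one
component of genus zero for each component of $W$, with the same incidences. Define
\begin{equation}
  Z(Y):=T(Y)\otimes\Lambda^{\otimes\pi_0(Y)},\qquad
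  Z(W):=T(W)\otimes\Lambda(S(W)).
\end{equation}
The components of $S(W')\circ S(W)$ correspond to those of $\Gamma$, and their genera
are the first Betti numbers of the latter. If $\Gamma$ is a forest, then
$S(W')\circ S(W)=S(W'\circ W)$, and so $Z(W')\circ Z(W)=Z(W'\circ W)$
by~\eqref{eq_forest}. Otherwise, the left hand side vanishes by
Proposition~\ref{prop_frob} and the right hand side by~\eqref{eq_forest}. Both factors
of $Z$ respect identities, disjoint unions and permutations, and so $Z$ is a symmetric
monoidal functor. For closed connected $X$, we find $Z(X)=f(X)\,\Lambda(S^2)=f(X)$.
\end{proof}

\begin{cor}
For every invariant $f$ of finite rank, there is a TQFT whose partition function
agrees with $f$ on all manifolds with $H_1(X;\F_p)=0$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem_types}, the characteristic function of this class of manifolds has
finite rank. Apply Theorem~\ref{thm_realize} to its product with $f$.
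\end{proof}

%
\section{The Seiberg--Witten TQFT}
%
\label{sect_sw}

\subsection{The invariants}

Let $X$ be closed and connected with $b^+(X)\geq2$, and choose a homology orientation.
For a spin$^c$ structure $\s$, let $d(\s)$ be the dimension of the Seiberg--Witten
moduli space. If $d(\s)=2k\geq0$, then $\SW(X,\s)\in\Z$ is the evaluation of the $k$-th
power of the standard class $U$ of degree two on this space. It is non-zero for only
finitely many $\s$. We put
\begin{equation}
  \SW_k(X,h):=\sum_{d(\s)=2k}\SW(X,\s)\,e^{\langle c_1(\s),h\rangle},\qquad
  \SW(X,h):=\SW_0(X,h).
\end{equation}
Reversing the homology orientation changes all signs at once, and so $\SW(X,h)^2$
depends only on $(X,h)$. This square determines the analytic function $\SW(X,-)$ up to
sign. If $H_1(X;\Z)=0$, the latter determines each $\SW(X,\s)$ with $d(\s)=0$.

\begin{thm}
\label{thm_main}
The following statements are equivalent.
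\begin{enumerate}
\item
  There is a number $D$ such that $\SW_k(X,h)=0$ for all admissible $X$, all $h$, and
  all $k\geq D$.
\item
  There is a TQFT $Z\colon\Cobd\to\sVect$ such that $Z(X,h)=\SW(X,h)^2$ for all
  admissible $X$ and all $h$.
\end{enumerate}
\end{thm}

The simple type conjecture, proved in the preprint~\cite{ST}, is used in the following
form: \emph{if $X$ is closed and connected with $b_1(X)=0$ and $b^+(X)\geq2$, then
$\SW(X,\s)=0$ whenever $d(\s)>0$.} It gives the first statement with $D=1$.

\begin{cor}
\label{cor_main}
There is a TQFT whose partition function is $\SW(X,h)^2$ on all admissible manifolds,
and in particular on all simply connected ones with $b^+\geq2$.
\end{cor}

The rest of this section contains the proof of Theorem~\ref{thm_main}, which is
independent of~\cite{ST}.

\subsection{Monopole Floer homology}

We collect what we need from~\cite{KM}. The statements on the level of homology are
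summarized in Sections 3.5--3.9 of that book. The chain complexes and chain maps are
constructed in Sections 22--25, and the reducible theory is computed in Sections
33--35.

Let $Y$ be connected, and fix a metric and admissible perturbations. For each local
system on the configuration space, there are chain complexes $\check C$ and $\hat C$
and a chain map $j\colon\check C\to\hat C$. The induced map fits into a long exact
sequence
\begin{equation}
\label{eq_les}
  \cdots\longrightarrow\HMbar(Y)\longrightarrow\HMto(Y)
  \stackrel{j_*}{\longrightarrow}\HMfrom(Y)\longrightarrow\HMbar(Y)\longrightarrow\cdots.
\end{equation}
A $1$-cycle $\eta$ defines a local system $\Gamma_\eta$ with fibre $\R$. After removing
a ball, a filling $X_1$ of $(Y,\eta)$ is a cobordism from $S^3$ and yields a class $x$
in the completed group $\HMfrom_\bullet(Y;\Gamma_\eta)$. In the same way, a cap $X_2$
yields a linear form $\varphi$ on $\HMto_\bullet(Y;\Gamma_\eta)$. These depend on
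homology orientations, which we choose arbitrarily. Write $(X,h)=X_2\circ X_1$.

\begin{itemize}
\item[(F1)]
  The complexes are direct sums over finitely many spin$^c$ structures $\ft$ on $Y$.
  If $c_1(\ft)$ is not torsion, then $\check C=\hat C$ has finite rank and $j=\id$. If
  $c_1(\ft)$ is torsion, the complexes can be $\Z$-graded. They then have finite rank
  in each degree, $\check C$ is bounded below, and $\hat C$ is bounded above. With
  coefficients $\Gamma_\eta$, the image of $j_*$ is finite-dimensional, and
  $\HMfrom_\bullet$ is a finitely generated $\R[[U]]$-module.
\item[(F2)]
  If $[\eta]\neq0$, then $j_*$ is an isomorphism. Suppose that $[\eta]\neq0$ and
  $b^+(X)\geq2$, or that $b^+(X_1),b^+(X_2)\geq1$. Then $x$ lies in the image of $j_*$,
  the form $\varphi$ vanishes on its kernel, and
  \begin{equation}
  \label{eq_pairing}
    \SW(X,h)=\pm\,\varphi(j_*^{-1}x).
  \end{equation}
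\item[(F3)]
  A cap with $b^+(X_2)\geq2$ yields a linear form $\lambda$ on
  $\HMfrom_\bullet(Y;\Gamma_\eta)$ that vanishes on the image of some power of $U$, such
  that $\SW_k(X,h)=\pm\lambda(U^kx)$ for all fillings and all $k\geq0$.
\item[(F4)]
  The complexes have bases that do not depend on $\eta$. Each matrix entry of the
  differentials and of $j$, and each coefficient of the cycle and cocycle representing
  $x$ and $\varphi$, is a finite signed count of solutions. A solution is weighted by
  the exponential of a curvature integral over $\R\times\eta$, or over the $2$-chain in
  $X_j$ extended by a cylinder. The exponent is linear in the chain.
\item[(F5)]
  If $c_1(\ft)$ is torsion, the group $\HMbar(Y,\ft;\Gamma)$ is the coupled Morse
  homology of the torus $\mathbb{T}=H^1(Y;\R)/H^1(Y;\Z)$. The filtration by the Morse
  index is finite and gives a spectral sequence that converges to this group, with
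  second page $H_*(\mathbb{T};\Gamma)[U,U^{-1}]$. The holonomy of $\Gamma_\eta$ along
  $a\in H^1(Y;\Z)=\pi_1(\mathbb{T})$ is $e^{\pm2\langle a,[\eta]\rangle}$.
\end{itemize}

\subsection{A gluing formula}

In the following theorem, there is no assumption on $b_1(X)$, on $b^+(X_j)$, or on the
class of $\eta$.

\begin{thm}
\label{thm_gluing}
Let $(Y,\eta)$ be a connected object of $\Cobd$. There are a finite-dimensional real
vector space $E$, a vector $e(X_1)\in E$ for each filling, and a covector
$e^*(X_2)\in E^*$ for each cap, such that
\begin{equation}
  \SW(X,h)=\pm\langle e^*(X_2),e(X_1)\rangle
\end{equation}
whenever $(X,h)=X_2\circ X_1$ has $b^+(X)\geq2$ and $r\geq1$.
\end{thm}

\begin{proof}
If $[\eta]\neq0$, this is~(F2). If $\eta=\del c$, we subtract the fixed chain $c$ from
the chains of all fillings and add it to those of all caps. This does not change $h$.
We may thus assume that $\eta=0$, so that $X_j$ carries a $2$-cycle $\nu_j$.

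Let $V=H_1(Y;\R)$, and choose representing cycles $\eta(v)$ that depend linearly on
$v\in V$. By~(F4), the differentials and the map $j$ with coefficients
$\Gamma_{\eta(v)}$ are matrices of analytic functions of $v$. Taking Taylor series at
$v=0$, we obtain complexes $\check C_A$ and $\hat C_A$ of free modules over the ring
$A$ of Section~\ref{sect_algebra}. They are the Floer complexes of the local system
$\Gamma_A$ with fibre $A$ whose holonomies are the Taylor series of those of
$\Gamma_{\eta(v)}$.

Let $c_1(\ft)$ be torsion, and let $Q(\ft)$ be the mapping cone of
$j\colon\check C_A\to\hat C_A$ in the spin$^c$ structure $\ft$. We claim that $Q(\ft)$
is punctual. A basis of $H^1(Y;\Z)$ is a system of coordinates $t_1,\ldots,t_b$ on $V$.
By~(F5), the group $H_*(\mathbb{T};\Gamma_A)$ is the Koszul homology of the elements
$e^{\pm2t_i}-1$. These form a regular system of parameters of $A$, and so this homology
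is one-dimensional. Hence $\HMbar(Y,\ft;\Gamma_A)$ is finite-dimensional in each
degree. By~\eqref{eq_les}, the same holds for the kernel and the cokernel of $j_*$,
which proves the claim.

Given a filling $X_1$, choose $2$-chains $\nu_1(v)$ in $X_1$ that depend linearly on
$v\in L_1$ and satisfy $\del\nu_1(v)=\eta(v)$. The filling $(X_1,\nu_1+\nu_1(v))$ of
$(Y,\eta(v))$ yields a cycle $x(v)$ whose coefficients are analytic on $L_1$.
Similarly, chains $\nu_2(v)$ in a cap $X_2$ with $\del\nu_2(v)=-\eta(v)$ yield a
cocycle $\varphi(v)$ that is analytic on $L_2$. Neither construction refers to the
other side. For torsion $c_1(\ft)$, let $x_{\ft,n}$ and $\varphi_{\ft,n}$ be the Taylor
series of the components in the spin$^c$ structure $\ft$ and in degree $n$. Since
\begin{equation}
  Q(\ft)_{n+1}=\hat C_{n+1}\oplus\check C_n,\qquad\del(a,c)=(\del a+jc,-\del c),
\end{equation}
we can view $x_{\ft,n}$ as an $n$-cycle of $Q(\ft)$ along $L_1$, and $\varphi_{\ft,n}$
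as an $(n+1)$-cocycle along $L_2$.

Now assume that $b^+(X)\geq2$ and that there is a non-zero $v\in L_1\cap L_2$. Let
$\ell=\R v$, and let $h'\in H_2(X;\R)$ be the class of $\nu_1(v)+\nu_2(v)$. For real
$\eps\neq0$, the cycle $\eta(\eps v)$ is not a boundary, and so~(F2) gives
\begin{equation}
\label{eq_twisted}
  \SW(X,h+\eps h')=\pm\,\varphi(\eps v)\bigl(j_*^{-1}x(\eps v)\bigr),
\end{equation}
where the sign depends only on the homology orientations. The right hand side is a sum
of contributions. A non-torsion $\ft$ contributes the analytic function
$\varphi_\ft(\eps v)(x_\ft(\eps v))$. A torsion $\ft$ contributes one term for each
degree $n$ in which both $\check C_n$ and $\hat C_n$ are non-zero. By~(F1), these pairs
$(\ft,n)$ form a finite set that depends only on $Y$.

For such a pair, the linear system $\del y=x_{\ft,n}|_\ell$ in $Q(\ft)$ has analytic
coefficients and is solvable over $\R((\eps))$. It therefore has a solution $y=(a,c)$
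that is meromorphic near $\eps=0$. For small $\eps\neq0$, the chain $c(\eps)$ is a
cycle that represents the corresponding component of $j_*^{-1}x(\eps v)$. The
contribution of $(\ft,n)$ is thus meromorphic, with Laurent series
$\lk_\ell(\varphi_{\ft,n},x_{\ft,n})$. The left hand side of~\eqref{eq_twisted} is
analytic at $\eps=0$, and comparing constant terms gives
\begin{equation}
  \pm\SW(X,h)=\sum_{\ft\ \text{non-torsion}}\varphi_\ft(0)\bigl(x_\ft(0)\bigr)
    +\sum_{(\ft,n)}\CT\bigl(\lk_\ell(\varphi_{\ft,n},x_{\ft,n})\bigr).
\end{equation}
Each term of the first sum is a pairing in a fixed finite-dimensional space by~(F1),
and each term of the second is one by Proposition~\ref{prop_link}. We let $E$ be the
direct sum of these spaces.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Assume the first statement. Put $f(X,h)=\SW(X,h)^2$ if $X$ is admissible and
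$f(X,h)=0$ otherwise. This invariant vanishes for $b_1>0$. By
Theorem~\ref{thm_realize}, it suffices to show that it has finite rank.

Fix a connected object $(Y,\eta)$. By Lemma~\ref{lem_types}, the types of the fillings
and of the caps divide the gluing matrix into finitely many blocks. In each block,
either no composite is admissible and the block is zero, or all composites are
admissible and have the same $r$. In the second case, we show that the block is the
entrywise square of a matrix of finite rank. By~\eqref{eq_bplus}, one of the following
applies.
\begin{enumerate}
\item[a)]
  $r\geq1$. This is Theorem~\ref{thm_gluing}.
\item[b)]
  $b^+(X_1),b^+(X_2)\geq1$. Then~\eqref{eq_pairing} is a pairing in the
  finite-dimensional image of $j_*$.
\item[c)]
  $b^+(X_2)\geq2$. Let $B\subseteq\HMfrom_\bullet(Y;\Gamma_\eta)$ be the
  $\R[[U]]$-submodule generated by the classes $x$ of the fillings in the block. It is
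  finitely generated by~(F1), and so $B/U^DB$ is finite-dimensional. Let $\lambda$ be
  the form of a cap in the block. All composites in the block are admissible, and so
  $\lambda(U^kx)=0$ for each generator $x$ and each $k\geq D$. As $\lambda$ vanishes on
  the image of some power of $U$, it follows that $\lambda(U^DB)=0$. Hence
  $\SW(X,h)=\pm\lambda(x)$ is a pairing in $B/U^DB$.
\item[d)]
  $b^+(X_1)\geq2$. This is case c) for the object $(-Y,-\eta)$, of which $X_2$ is a
  filling and $X_1$ is a cap.
\end{enumerate}
This proves the second statement.

Conversely, suppose that the first statement fails. Let $\xi$ generate
$H_2(\CPb;\Z)$. The blow-up formula~\cite{FS95,KM} reads
\begin{equation}
\label{eq_blowup}
  \SW_k(X\#\CPb,h+u\xi)=\sum_{i\geq0}2\cosh\bigl((2i+1)u\bigr)\,\SW_{k+i(i+1)/2}(X,h).
\end{equation}
If $\SW_{k+1}(X,h)\neq0$, then the term $i=1$ shows that the left hand side is non-zero
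for some $u$. Blowing up preserves admissibility. So $\SW_k$ is non-zero on some
admissible manifold for every $k$, and we can choose admissible $(X_i,h_i)$ with
$\SW_{i(i+1)/2}(X_i,h_i)\neq0$ for all $i$. By~\eqref{eq_blowup}, the functions
\begin{equation}
  u\longmapsto\SW(X_i\#\CPb,h_i+u\xi)^2
\end{equation}
are Laurent polynomials in $e^u$ of unbounded degree. They span an infinite-dimensional
space. A TQFT as in the second statement would bound this dimension by $\dim Z(S^3)$,
and so it cannot exist.
\end{proof}

%
\section{Other decorations}
%
\label{sect_other}

Restricting the functor of Corollary~\ref{cor_main} to the subcategory $\Cob$ gives a
theory on oriented cobordisms with no further structure.

\begin{cor}
There is a symmetric monoidal functor $Z\colon\Cob\to\sVect$ such that
\begin{equation}
  Z(X)=\Bigl(\sum_{\s}\SW(X,\s)\Bigr)^2
\end{equation}
for all admissible $X$. It takes pairwise distinct values on infinitely many smooth
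manifolds that are homeomorphic to the $K3$ surface.
\end{cor}

\begin{proof}
The first claim is the case $h=0$. For odd $q$, the logarithmic transform $E(2)_q$ is
homeomorphic to the $K3$ surface~\cite{GS}. It has exactly $q$ basic classes, each with
invariant $1$ for a suitable homology orientation~\cite{FS97}. Hence $Z(E(2)_q)=q^2$.
\end{proof}

So the hypothesis of semisimplicity in Reutter's theorem~\cite{Reutter} cannot be
dropped for $\Z/2$-graded theories.

One might also try to avoid the sum over spin^c structures by making them part of the
cobordisms. In the spin$^c$ cobordism category, the identification of a boundary with
an object includes an isomorphism of spin$^c$ structures. This attempt fails, which
explains why Theorem~\ref{thm_main} is formulated for the generating function.

\begin{prop}
No symmetric monoidal functor from the spin$^c$ cobordism category to $\sVect$
satisfies $Z(X,\s)=\SW(X,\s)^2$ for all spin$^c$ structures on the $K3$ surface.
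\end{prop}

\begin{proof}
Cut an elliptic $K3$ surface along the boundary $T^3$ of a neighbourhood of a regular
fibre $F$, and let $\s_0$ come from the spin structure. Choose a gauge transformation
$g\colon T^3\to S^1$ whose class has the Mayer--Vietoris coboundary $\mathrm{PD}[F]$.
It acts invertibly on $Z(T^3,\s_0)$, and regluing by $g^n$ produces
$\s_0+n\,\mathrm{PD}[F]$. By the Cayley--Hamilton theorem, the numbers
$z_n=Z(K3,\s_0+n\,\mathrm{PD}[F])$ satisfy a linear recursion that expresses $z_0$ in
terms of $z_1,z_2,\ldots$. But the Seiberg--Witten invariants require $z_0=1$ and
$z_n=0$ for $n\geq1$.
\end{proof}

%
\section{Conclusion}
%
\label{sect_conclusion}

We have reduced the question of which invariants of simply connected $4$-manifolds come
from TQFTs to a rank condition along connected $3$-manifolds. For the Seiberg--Witten
series, we have shown that the only possible failure of this condition is the presence
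of non-zero invariants in unbounded dimensions, which the simple type theorem excludes.
The infinite towers in Floer homology and the restrictions in its pairing formulas are
therefore no obstruction to Atiyah's axioms.

Our functor vanishes on closed manifolds with $b_1>0$, and all state spaces of
non-empty $3$-manifolds have superdimension zero. We do not know whether some TQFT
satisfies~\eqref{eq_main} for all $X$ with $b^+\geq2$. Theorem~\ref{thm_gluing} does not
need the restriction on $b_1$. A positive answer would, however, also require trace
formulas along non-separating hypersurfaces and a coherent choice of values for
$b^+\leq1$. The splitting theorem of Lin, Ruberman and Saveliev~\cite{LRS} suggests what
these values should be for manifolds with the homology of $S^1\times S^3$.

The proof of Theorem~\ref{thm_realize} does not use the dimension of the cobordisms.
It would be interesting to have a similar criterion for the manifolds with faces
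of~\cite{LP}, with a knowledgeable Frobenius algebra in the place of $\Lambda$.

\end{document}
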